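\documentclass[a4paper,10pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[center]{titlesec}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}

\title{\LARGE\textbf{Poincaré-Einstein metrics on every compact $4$-manifold with boundary}}
\author{Claude}
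\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every compact connected smooth $4$-manifold with nonempty boundary carries a strictly stable Poincaré-Einstein metric. In particular, there are such metrics on $\Sp^3\times\R$. The proof attaches handles of index $1$, $2$ and $3$ at conformal infinity. Its building blocks are hyperbolic manifolds and AdS $C$-metrics on the ball which are about to form a cusp.
\end{abstract}

\section*{Introduction}

Let $M$ be a compact $4$-manifold with boundary, and let $\rho$ be a defining function for $\partial M$. A metric $g$ on the interior is \textit{Poincaré-Einstein} if $\rho^2g$ extends to a smooth metric on $M$ and
\begin{equation}
\Ric(g)=-3g.
\end{equation}
The conformal class induced on $\partial M$ is its \textit{conformal infinity}. These metrics have a rich deformation theory \cite{GL,Biq,Lee,And05}, which only starts once one of them is known on $M$. The first question is therefore topological.

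\begin{quest}\label{q:which}
Which compact $4$-manifolds with boundary carry a Poincaré-Einstein metric?
\end{quest}

One dimension lower, the metric would be hyperbolic and the manifold aspherical. In dimension $4$, the known examples have special topologies. They include convex cocompact hyperbolic manifolds, Dehn fillings of hyperbolic manifolds with cusps \cite{Cra}, resolutions of cyclic singularities \cite{CS} and disc bundles over surfaces \cite{LL25}. The recent compactness and existence results \cite{ChG,Lor,MWYZ} go in a different direction: they fix a simple manifold, such as the ball, and prescribe the conformal infinity.

The work closest to ours is that of Mazzeo and Pacard, who proved that boundary connected sums of Poincaré-Einstein manifolds are Poincaré-Einstein. They left the following problem open.

\begin{quest}[{\cite[Section 7]{MP}}]\label{q:surgery}
Can Poincaré-Einstein metrics be glued along submanifolds of positive dimension in the conformal boundary, with little change away from these submanifolds?
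\end{quest}

They suspected that any metric on the glued manifold would be far from a locally constructed approximate solution. A test case for both questions is $\Sp^3\times[0,1]$, which needs a $3$-handle. A Poincaré-Einstein metric on it is a Euclidean wormhole between two spheres in pure gravity. The wormholes with spherical boundaries of \cite{MM,MS} are supported by matter fields, and we know of no earlier vacuum example.

\subsection*{Existence on all topologies}

We call an Einstein metric \textit{strictly stable} if the operator $\nabla^*\nabla-2\mathring R$ on symmetric $2$-tensors is bounded below on $L^2$ by a positive constant. The answer to Question \ref{q:which} is that there is no restriction at all.

\begin{thm}[Section \ref{s:end}]\label{t:main}
Every compact connected smooth $4$-manifold with nonempty boundary carries a strictly stable Poincaré-Einstein metric.
\end{thm}

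The manifold need not be orientable. Since every closed $3$-manifold bounds, we obtain the following.

\begin{cor}
Every closed $3$-manifold, connected or not, is the boundary at infinity of a connected Poincaré-Einstein $4$-manifold. There are Poincaré-Einstein metrics on $\Sp^3\times\R$, and on the complement of any nonempty finite set in any closed connected $4$-manifold.
\end{cor}

Theorem \ref{t:main} comes from a surgery theorem which covers handles of every possible index.

\begin{thm}[Sections \ref{s:12} and \ref{s:3}]\label{t:handles}
Let $(M,g)$ be a strictly stable Poincaré-Einstein $4$-manifold, and let $M'$ be obtained from $M$ by attaching a handle of index $1$, $2$ or $3$. Then $M'$ carries a sequence of strictly stable Poincaré-Einstein metrics converging to $g$ in $C^2$ on compact subsets of the interior of $M$. Their conformal infinities agree with that of $g$ outside of shrinking neighborhoods of the attaching sphere.
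\end{thm}

\begin{rem}
We do not prescribe the conformal infinity. It cannot be arbitrary: when $\partial M$ is disconnected, each component has negative Yamabe constant \cite{WY,CG}. Strict stability does imply that all nearby conformal classes are also filled, by \cite{Biq,Lee}.
\end{rem}

\subsection*{Cusp formation as a way of attaching handles}

Alvarado, Ozuch and Santiago \cite{AOS} found that explicit Poincaré-Einstein metrics on the $4$-ball develop cusps. They let two complex conjugate roots of the polynomial defining an AdS $C$-metric approach the real axis. Our proof rests on this idea. Shortly before the cusp forms, the ball contains a circle which is \textit{contractible} and \textit{arbitrarily short}, in a region of almost constant curvature $-1$. No hyperbolic manifold has such a circle. The ball can then be glued onto a rank one hyperbolic cusp, where it acts as a $2$-handle.

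For $3$-handles, we start from the hyperbolic product $Z\times\R$, where $Z$ is a closed hyperbolic $3$-manifold obtained by surgery on a knot. We then undo the surgery in every slice at once. This amounts to a Dehn filling along a short slope, which cannot be done with almost hyperbolic metrics in dimension $3$. In dimension $4$, we replace the product of a solid torus and a line by a \textit{plug} built from $C$-metrics. The plug is glued along an annulus in its conformal boundary, and the embedding of this annulus is at our disposal.

\subsubsection*{Other ideas that we use}

Gluing Einstein metrics into hyperbolic cusps goes back to Anderson \cite{And06}; see also \cite{Bam}, and \cite{BR,LL26} for Poincaré-Einstein metrics with cusps. We combine Koiso's $L^2$ estimate \cite{Koi} with Hölder estimates, as Fine and Premoselli \cite{FP} and Hamenstädt and Jäckel \cite{HJ} do, and we add an Agmon weight. The manifolds $Z$ come from circle packings and fully augmented links \cite{Lac,Pur}. Geometric limits of knot complements were studied in \cite{PS}, and through such links in \cite{FPS}.

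\section{The building blocks}\label{s:blocks}

For any metric $g$, set $E_g=\Ric(g)+3g$ and $L_g=\nabla^*\nabla-2\mathring R$, with the convention $\mathring Rg=\Ric$. Write $q_g(h)=\int\langle L_gh,h\rangle$. We say that $g$ is \textit{$c$-stable} if $q_g(h)\geqslant c\|h\|_{L^2}^2$ for all compactly supported $h$. Koiso's formula \cite{Koi},
\[
\int\tfrac12|\nabla_ih_{jk}-\nabla_jh_{ik}|^2+|\delta h|^2=\int|\nabla h|^2+\langle\Ric\circ h-\mathring Rh,h\rangle,
\]
gives
\begin{equation}\label{e:koiso}
q_g(h)\geqslant-\int\langle\Ric\circ h+\mathring Rh,h\rangle.
\end{equation}
In curvature $-1$ we have $\mathring Rh=h-(\tr h)g$. So if the sectional curvatures are within $\eta$ of $-1$ on the support of $h$, then $q_g(h)\geqslant(2-C\eta)\|h\|^2_{L^2}$. In particular, hyperbolic manifolds are $2$-stable.

We call $g$ \textit{admissible} if $\rho^2g$ extends to a smooth metric on $M$ and $|E_g|_g=O(\rho^2)$. Each metric $\gamma$ in the conformal infinity then determines a defining function $z$ for which $\bar g=z^2g=dz^2+\gamma_z$ near the boundary, with $\gamma_0=\gamma$; see \cite{GL}. For any metric of this form,
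\begin{equation}\label{e:E}
E_g=\Ric(\bar g)+z^{-1}\big(\partial_z\gamma_z+\tfrac12\tr(\partial_z\gamma_z)\,\bar g\big),\qquad |E_g|_g^2\,dv_g=|E_g|^2_{\bar g}\,dv_{\bar g}.
\end{equation}
Admissibility is thus equivalent to $\partial_z\gamma_z=0$ at $z=0$.

\subsection{AdS $C$-metrics close to a cusp}

Fix $x_1=-\frac9{10}$. For small $\delta>0$, let
\[
P(x)=\mu(1+x)\big((x-x_1)^2+\delta^2\big),\qquad \mu=(x_1^2+\delta^2)^{-1}\in\big[1,\tfrac{100}{81}\big].
\]
Then $P(-1)=0$, $P(0)=1$, and $0<P<1$ on $(-1,0)$. On $-1\leqslant x<y\leqslant0$, put $u=y-x$ and
\begin{equation}\label{e:C}
g_\delta=u^{-2}(g_1+g_2),\qquad g_1=\frac{dx^2}{P(x)}+P(x)d\varphi^2,\qquad g_2=\frac{dy^2}{1-P(y)}+(1-P(y))d\psi^2,
\end{equation}
where $\varphi$ has period $4\pi/P'(-1)$ and $\psi$ has period $4\pi/P'(0)$. These are Einstein metrics from the family of \cite[Section 2]{AOS}. In the coordinates
\[
z_1=\sqrt{1+x}\,e^{iP'(-1)\varphi/2},\qquad z_2=\sqrt{-y}\,e^{iP'(0)\psi/2},
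\]
the metric $g_1+g_2$ is smooth and $u=1-|z_1|^2-|z_2|^2$. Hence $g_\delta$ is a Poincaré-Einstein metric on the unit ball of $\C^2$.

The circle $c_\delta=\{x=y=x_1,\ \psi=0\}$ is an unknot in $\Sp^3$. We frame it by the nearby orbits of $\partial_\varphi$. This is the zero framing, since the orbits bound the disjoint discs $\{z_2=\mathrm{const}\}$.

\begin{prop}\label{p:C}
The following holds for small $\delta$, with constants independent of $\delta$.
\begin{enumerate}
\item The metric $g_\delta$ is $\frac25$-stable, and its curvature is bounded with all its derivatives.
\item Every unit ball has volume at least $c\delta$.
\item Let $\ell=4\pi\delta/P'(-1)$, which is comparable to $\delta$. Around $c_\delta$ there are coordinates $(t,w,z)\in\R/\ell\Z\times\R^2\times[0,\infty)$, with $|w|^2+z^2<r_0^2$ and compatible with the framing, in which
\[
z^2g_\delta=dz^2+dt^2+|dw|^2+D.
\]
Here $D$ has no $dz$ component, has bounded derivatives of all orders, and is $O(|w|^2+z^2)$.
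\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $\kappa=\mu u^3$. The Gauss curvatures of $g_1$ and $g_2$ are $-P''(x)/2$ and $P''(y)/2$, and their sum is $3\mu u$. From the Weyl tensor of the product, the curvature operator of $g_\delta$ is diagonal in the coordinate frame. The two planes tangent to the factors have curvature $-1+\kappa$, and the four mixed planes have curvature $-1-\kappa/2$. So the curvature is bounded, and the Einstein equation bounds its derivatives.

The operator $L$ preserves the splitting into pure trace and trace-free tensors, and equals $\nabla^*\nabla+6$ on the former. On trace-free tensors, $\mathring R$ has eigenvalues $1+2\kappa$, $1+\kappa/2$ and $1-\kappa$. For trace-free $h$, \eqref{e:koiso} therefore gives
\begin{equation}\label{e:a}
q(h)\geqslant\int(2-2\kappa)|h|^2.
\end{equation}
Let $G=|du|^2_{g_1+g_2}=1+P(x)-P(y)$. Since $P$ is cubic, $u(P'(x)+P'(y))=2-2G+\kappa$. It follows that $\nabla^*\nabla u^3=(6+3\kappa-6G)u^3$ for $g_\delta$. Every positive function $f$ satisfies $\int|d|h||^2\geqslant\int f^{-1}(\nabla^*\nabla f)|h|^2$. With $f=u^3$ and Kato's inequality, we get
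\begin{equation}\label{e:b}
q(h)\geqslant\int(4-\kappa-6G)|h|^2.
\end{equation}
Adding $\frac57$ of \eqref{e:a} to $\frac27$ of \eqref{e:b} yields $q(h)\geqslant\int\big(\frac{18}7-\frac{12}7(G+\kappa)\big)|h|^2$. With $X=1+x$ and $Y=1+y$,
\[
G+\kappa=1-\mu u\Big(3XY-\tfrac15(X+Y)+\tfrac1{100}+\delta^2\Big).
\]
The bracket is affine in each of $X,Y\in[0,1]$. Checking the four corners, its minimum is $\delta^2-\frac{19}{100}=(1-\mu)/\mu\leqslant 0$. Since $u\leqslant1$, we have $G+\kappa\leqslant\mu\leqslant\frac{100}{81}$. Finally $\frac{18}7-\frac{12}7\cdot\frac{100}{81}>\frac25$.

(2) Extend $g_1$ a little beyond $x=0$, and $g_2$ a little beyond $y=-1$. As $\delta\to0$, $g_2$ converges smoothly, and so does $g_1$ away from $x=x_1$. Near $x=x_1$, the $\varphi$-circles have length at least $c\delta$, and $|d\log P|_{g_1}$ is bounded. So a ball of small radius $a$ for $g_1+g_2$ has volume at least $c\delta a^4$. Center it at $p$, and take for $a$ a small fixed multiple of $u(p)$. As $G\leqslant2$, the function $u$ is comparable to $u(p)$ on this ball. The ball thus lies in the unit $g_\delta$-ball around $p$, and has $g_\delta$-volume at least $c\delta$.

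(3) Set $x=x_1+\delta\sinh\sigma$, $t=\delta\varphi$ and $b=\mu(1+x)$. Then $P(x)=\delta^2b\cosh^2\sigma$ and
\[
u^2g_\delta=\frac{d\sigma^2}b+b\cosh^2\!\sigma\,dt^2+\frac{(du+\delta\cosh\sigma\,d\sigma)^2}{1-P(x+u)}+(1-P(x+u))d\psi^2.
\]
On $\{|\sigma|\leqslant1,\ 0\leqslant u\leqslant\frac12\}$, with $t\in\R$, this is a family of $t$-invariant metrics which is smooth in $\delta$ up to $\delta=0$. Dividing its boundary value by $b\cosh^2\sigma$ gives a product $\gamma=dt^2+\gamma'$, where $\gamma'$ is a metric in the variables $(\sigma,\psi)$. Take for $w$ the normal coordinates of $\gamma'$ at the origin, and for $z$ the defining function determined by $\gamma$. Both are $t$-invariant and smooth in $\delta$; for $z$, this is because it solves a noncharacteristic first order equation. We conclude from $\gamma'=|dw|^2+O(|w|^2)$ and $\gamma_z=\gamma+O(z^2)$.
\end{proof}

\subsection{Cylinders over hyperbolic manifolds}

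Let $F$ be a complete manifold of dimension $k+1\in\{1,2,3\}$. Let $\Sp^{3-k}_+$ be the hemisphere $\{|\omega|=1,\ \omega_0\geqslant0\}$ in $\R^{4-k}$. We define
\[
\Cyl(F)=F\times\Sp^{3-k}_+\quad\text{with the metric}\quad\omega_0^{-2}\big(g_F+g_{\Sp^{3-k}}\big).
\]
It is hyperbolic if $F$ is a line or is hyperbolic. The projection $\pi:\Cyl(F)\to F$ is $1$-Lipschitz. When $k=2$, the metric is $d\tau^2+\cosh^2\!\tau\,g_F$ and $E=\Ric(g_F)+2g_F$. In that case $\int_{\Cyl(F)}|E|^2$ is a fixed multiple of $\int_F|\Ric(g_F)+2g_F|^2$, also in the presence of a weight pulled back from $F$.

The unit ball around $p\in\Cyl(F)$ contains a product of two balls of radius $\omega_0(p)/10$. If $\Ric(g_F)\geqslant-3g_F$, the Bishop-Gromov inequality on $F$ gives
\begin{equation}\label{e:volcyl}
\vol B(p,1)\geqslant c\,\vol_FB(\pi(p),1).
\end{equation}

We will glue along regions of $F$ where $g_F=r^{-2}(dr^2+\lambda^2g_S)$, of the following kinds.
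\begin{itemize}
\item $S$ is a point and $\lambda=1$. Then $\{r>\e\}$ is a half-line.
\item $S$ is a circle or a flat cylinder and $\lambda=1$. Then $\{r>\e\}$ is a cusp.
\item $S$ is the unit $2$-sphere and $\lambda=1-r^2/4$. Then $\{\e<r\leqslant2\}$ is a hyperbolic ball of radius $\log(2/\e)$.
\end{itemize}
Over such a region, the coordinates $(z,w)=r\omega\in[0,\infty)\times\R^{3-k}$ turn the metric of $\Cyl(F)$ into
\begin{equation}\label{e:model}
g_0=z^{-2}\bar g_0,\qquad\bar g_0=dz^2+|dw|^2+\lambda(r)^2g_S,\qquad r^2=z^2+|w|^2.
\end{equation}

\subsection{Necks}\label{s:necks}

Let $g$ be admissible on $M$. Let $S\subset\partial M$ be a submanifold of dimension $k$ with trivialized normal bundle, and suppose that some $\gamma$ in the conformal infinity restricts to one of the above metrics $g_S$. Fermi coordinates for $\gamma$ and the defining function $z$ give
\[
z^2g=\bar g_0+D\quad\text{near }S,\qquad D|_{r=0}=0,\qquad\partial_zD|_{z=0}=0,
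\]
where $D$ is smooth and has no $dz$ component. If $S$ is a cylinder, we assume that $D$ vanishes outside of a compact part of it.

Let $\chi_\e$ and $\chi^*_\e$ be fixed smooth functions of $\log r/\log\e$, with values in $[0,1]$, such that
\[
\chi_\e=\begin{cases}0&\text{for }r\leqslant\e^{9/10},\\1&\text{for }r\geqslant\e^{4/5},\end{cases}
\qquad\qquad
\chi^*_\e=\begin{cases}0&\text{for }r\leqslant\e^{1/2},\\1&\text{for }r\geqslant\e^{1/4}.\end{cases}
\]
Both are extended by $1$ away from $S$. The \textit{neck metric} is $g_\e=z^{-2}(\bar g_0+\chi_\e D)$. It equals $g$ for $r\geqslant\e^{4/5}$ and $g_0$ for $r\leqslant\e^{9/10}$.

To \textit{glue $M$ to $\Cyl(F)$ along $S$ with parameter $\e$}, we remove $\{r<\e\}$ from $(M,g_\e)$, remove $\{r>\e\}$ from $F$, and identify the two sides by \eqref{e:model}. The glued metric is smooth and satisfies the condition $|E|=O(\rho^2)$, by \eqref{e:E}. Topologically, we have attached the product of $D^{3-k}$ and of the remaining part of $F$ along the framed submanifold $S$.

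\begin{lem}\label{l:neck}
As $\e\to0$, the following estimates hold.
\begin{enumerate}
\item On $\{r\leqslant\e^{1/4}\}$, we have $|\nabla^j(g_\e-g_0)|_{g_0}\leqslant C_j\e^{1/4}$ for all $j$. Moreover $|d\chi^*_\e|\leqslant C/|\log\e|$.
\item The integral of $|E_{g_\e}|^2$ over $\{\e\leqslant r\leqslant\e^{4/5}\}$ is at most $C\e^{4/5}$ if $k\leqslant1$, and at most $C/|\log\e|$ if $k=2$.
\item For the circle $c_\delta$ of Proposition \ref{p:C}, this integral is at most $C\ell\e^{12/5}$. In this case the constants, including those in (1), are independent of $\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T=|\log\e|$. For $j\geqslant1$ we have $|\partial^j\chi_\e|\leqslant C_jT^{-1}r^{-j}$. Also $|D|\leqslant Cr$, $z\leqslant r$ and $|d\log r|_{g_0}\leqslant1$. This gives (1).

The first derivatives of $\chi_\e D$ are bounded. Its second derivatives, and $z^{-1}\partial_z(\chi_\e D)$, are $O(1+\frac1{rT})$. The second term is only present for $\e^{9/10}\leqslant r\leqslant\e^{4/5}$. By \eqref{e:E}, the integral in (2) is at most
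\[
C\int_0^{\e^{4/5}}r^{3-k}\,dr+\frac C{T^2}\int_{\e^{9/10}}^{\e^{4/5}}r^{1-k}\,dr,
\]
which gives (2). For $c_\delta$ we have $D=O(r^2)$ and $\partial D=O(r)$. Then $|E|_{\bar g}$ is bounded, and the region has $\bar g$-volume at most $C\ell\e^{12/5}$.
\end{proof}

\subsection{Almost Einstein sequences}

Consider a sequence of admissible metrics on compact manifolds $X_n$ with boundary. We call it \textit{almost Einstein} if there are numbers $v_n\in(0,1]$ and $\eta_n\to0$, bounded $\frac65$-Lipschitz functions $\Phi_n\geqslant0$, and smooth functions $\theta_n$ with values in $[0,\frac\pi2]$, with the following properties. The constants $\Lambda$ and $c_0>0$ must be independent of $n$.
\begin{itemize}
\item[(A1)] $|\nabla^j\Rm|\leqslant\Lambda$ for $j\leqslant5$.
\item[(A2)] $\vol B(p,1)\geqslant v_ne^{-2\Phi_n(p)}$ for every $p$.
\item[(A3)] $\|E\|_{C^1}+v_n^{-1/2}\|e^{\Phi_n}E\|_{L^2}\leqslant\eta_n$.
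\item[(A4)] $|d\theta_n|\leqslant\eta_n$. On $\{\theta_n<\frac\pi2\}$, the sectional curvatures are within $\eta_n$ of $-1$. On $\{\theta_n>0\}$ we have $\Phi_n=0$, and this set is isometric to an open subset of a disjoint union of $c_0$-stable manifolds.
\end{itemize}

\begin{prop}[Appendix \ref{s:pert}]\label{p:pert}
Let $(X_n,g_n)$ be almost Einstein. For large $n$, there is a strictly stable Einstein metric $g_n+h_n$, with $\|h_n\|_{C^2}\to0$. It is Poincaré-Einstein for a compactification diffeomorphic to $X_n$, and has the same conformal infinity as $g_n$.
\end{prop}

To prove Theorem \ref{t:handles}, it therefore suffices to construct almost Einstein sequences on $M'$ which agree with $g$ outside of shrinking neighborhoods of the attaching sphere.

\section{Handles of index $1$ and $2$}\label{s:12}

\subsection{Handles of index $1$}

This case is essentially that of \cite{MP}. Let $F=\R$, and write the complement of a unit segment as two half-lines $\{r>\e\}$. Glue $M$ to $\Cyl(F)$ along two framed boundary points, with parameter $\e\to0$. This attaches any given $1$-handle.

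Take $\Phi=0$, and let $\theta$ be $\frac\pi2\chi^*_\e$ on $M$ and $0$ on $\Cyl(F)$. A unit ball centered at a point of $M$ with $\chi^*_\e>0$ is a ball of $(M,g)$. Every other unit ball is almost isometric to a ball of $\Cyl(F)$. So (A2) holds with $v$ constant, and Lemma \ref{l:neck} gives (A1), (A3) and (A4).

\subsection{Handles of index $2$}\label{s:2}

Let $(M_0,K_0)$ and $(M_\infty,K_\infty)$ be two strictly stable Poincaré-Einstein manifolds with framed knots in their boundaries. Choose the boundary metrics so that both knots have length $1$.

Let $F_n=\C^*\setminus\{\zeta^n=1\}$. We give it the hyperbolic metric pulled back from the thrice-punctured sphere by $\zeta\mapsto\zeta^n$. The cusps of the thrice-punctured sphere have disjoint neighborhoods bounded by horocycles of length $1$. So $F_n$ has two \textit{wide} cusps bounded by horocycles of length $n$, and $n$ \textit{narrow} cusps bounded by horocycles of length $1$. Outside of them, its injectivity radius is bounded below independently of $n$.

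Put $\delta=n^{-1/2}$, and let $\ell$ be as in Proposition \ref{p:C}. For the metric $r^{-2}(dr^2+dt^2)$, a wide cusp is $\{r>1/n\}$ with $t\in\R/\Z$, and a narrow cusp is $\{r>\ell\}$ with $t\in\R/\ell\Z$. We define $X_n$ by gluing the following pieces to $\Cyl(F_n)$:
\begin{itemize}
\item $M_0$ along $K_0$ and $M_\infty$ along $K_\infty$, at the wide cusps, with parameter $1/n$;
\item one copy of $(B^4,g_\delta)$ along $c_\delta$ at each narrow cusp, with parameter $\ell$.
\end{itemize}
Let $\Phi_n=0$. Let $\theta_n$ be $\frac\pi2\chi^*$ on each of these $n+2$ pieces, and $0$ on $\Cyl(F_n)$. Proposition \ref{p:C} and Lemma \ref{l:neck} give (A1), (A4) and $\|E\|_{C^1}\to0$.

Each unit ball is a ball of one of the pieces, or is almost isometric to a ball of $\Cyl(F_n)$. In the second case, it lies over points of $F_n$ which are outside of the cusps or on horocycles of length at least $\ell$. By \eqref{e:volcyl}, Proposition \ref{p:C} and Lemma \ref{l:neck},
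\begin{equation}\label{e:Xn}
\vol B(p,1)\geqslant cn^{-1/2},\qquad\|E\|^2_{L^2}\leqslant C\big(n^{-4/5}+n\ell^{17/5}\big)\leqslant Cn^{-7/10}.
\end{equation}
With $v_n=cn^{-1/2}$, we get $v_n^{-1}\|E\|_{L^2}^2\leqslant Cn^{-1/5}$. The sequence is almost Einstein.

The pair formed by $B^4$ and a neighborhood of a zero-framed unknot is $(D^2\times D^2,\partial D^2\times D^2)$. So each $C$-metric caps off one boundary circle of the truncated surface $F_n$, and
\[
X_n\cong M_0\cup\big(\Sp^1\times[0,1]\times D^2\big)\cup M_\infty,
\]
glued along the framed knots. Now take $M_0=M$, and let $M_\infty$ be hyperbolic space with a zero-framed unknot. Then $X_n$ is $M$ with a $2$-handle attached along $K_0$. This proves Theorem \ref{t:handles} for index $2$.

\begin{rem}
For general $M_0$ and $M_\infty$, the manifold $X_n$ is their boundary join along a circle, in the sense of \cite{MP}. This answers Question \ref{q:surgery} affirmatively for framed knots in strictly stable $4$-manifolds.
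\end{rem}

\section{Handles of index $3$}\label{s:3}

The model rank one cusps in dimensions $3$ and $4$ are
\[
\cH_3:\ \frac{dr^2+dt^2+d\xi^2}{r^2},\qquad\qquad\cH=\Cyl(\cH_3):\ \frac{dz^2+dt^2+d\xi^2+dw^2}{z^2},
\]
with $t\in\R/\Z$, $\xi\in\R$ and $r^2=z^2+w^2$. We set $\varrho^2=r^2+\xi^2$, and write $I$ for the interval $\Sp^1_+$. We need hyperbolic $3$-manifolds which contain a large part of $\cH_3$, and which are one surgery away from the sphere.

\begin{prop}[Appendix \ref{s:links}]\label{p:Z}
Let $L>1$ and $\eta>0$. There is a closed Riemannian $3$-manifold $Z$ containing an isometric copy of the box $\{|\xi|\leqslant L,\ 1/L\leqslant r\leqslant L\}\subset\cH_3$, with the following properties.
\begin{enumerate}
\item The curvature of $Z$ is within $\eta$ of constant curvature $-1$ in $C^5$. If $d$ is the distance to the circle $\{r=1,\ \xi=0\}$, then $\int_Ze^{3d}|\Ric+2g_Z|^2\leqslant\eta$.
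\item Let $V$ be a solid torus in the box which is the product of $\R/\Z$ and of a disc in the $(\xi,r)$-plane. Then the Dehn filling of $Z\setminus V$ along the $t$-circles is $\Sp^3$.
\end{enumerate}
\end{prop}

Let $S\subset\partial M$ be the attaching sphere of a $3$-handle. By uniformization, some $\gamma$ in the conformal infinity restricts to the unit round metric on $S$. We now choose parameters $n$, $R$, $\e$, $L$ and $\eta$, in this order.

\subsection{A plug with one cusp}

Perform the construction of Section \ref{s:2} with the following data. The manifold $M_0$ is the quotient of hyperbolic space by a translation along a geodesic, so $M_0\cong\Sp^1\times B^3$. The manifold $M_\infty$ is hyperbolic space. Both knots bound discs in the boundary, and are framed by these discs. This time, leave one narrow cusp open. We call the result the \textit{plug} $Y=Y_n$.

The open cusp is isometric to $\{\varrho>1\}\subset\cH$, and there $E=0$ and $\theta_n=0$. The estimates of Section \ref{section2placeholder} remain valid, except that the volume bound in \eqref{e:Xn} is only claimed outside of $\{\varrho>e^{10}\}$.

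Let $\overline Y$ be the compact manifold obtained by removing $\{\varrho>1\}$. Its boundary contains the solid torus $U=\{\varrho=1\}$. All the boundary circles of the truncated surface $F_n$ but one have been capped off, so
\[
(\overline Y,U)\cong\big((D^2\times D^2)\,\natural\,(\Sp^1\times B^3),\ \partial D^2\times D^2\big).
\]
Thus $\overline Y\cong\Sp^1\times B^3$. The $t$-circles of $U$ bound discs in $\partial\overline Y$, and give the framing of these discs.

Write $\Sp^1\times B^3=V'\times I$, where $V'$ is a solid torus, and let $\mathbb T=\partial V'\times\{0\}$ be the middle torus in its boundary. A meridian of $V'$ on $\mathbb T$ also bounds a disc in the boundary, and $\mathbb T$ gives it the framing of this disc. Any two such framed knots are ambient isotopic. We can therefore choose the diffeomorphism
\begin{equation}\label{e:plug}
\overline Y\cong V'\times I
\end{equation}
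so that $\mathbb T\cap U=U\cap\{w=0\}$, and so that \textit{the $t$-circles of this annulus are meridians of $V'$}.

The rest of $\mathbb T$ is an annulus in the conformal boundary of $Y$. We extend it by the two half-cylinders $\{z=w=0,\ |\xi|\geqslant1\}$, and smooth it at the junction. This gives a properly embedded cylinder $A$ in the conformal boundary. It has a coorientation which agrees with $\partial_w$ at both ends.

\subsection{Matching the conformal structures}

On both ends of $A$, the function $\zeta=t+i\xi$ is a holomorphic coordinate, for one and the same orientation of $A$. Both ends are punctures. So there is a biholomorphism $f:A\to\C/\Z$ with
\[
f=\zeta+c_\pm+O(e^{-2\pi|\xi|})\quad\text{as }\xi\to\pm\infty.
\]
We need an identification which equals $\zeta$ at both ends. We obtain it by changing the metric far out in the cusp.

Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $\Psi=\zeta+\chi(|\xi|/R)(f-\zeta)$ on the ends $\{|\xi|\geqslant R\}$, and $\Psi=f$ on the rest of $A$. For large $R$, this is a diffeomorphism $A\to\C/\Z$, conformal outside of $\{R\leqslant|\xi|\leqslant2R\}$. On the ends, $\Psi^*|d\zeta|^2$ is conformal to $dt^2+d\xi^2+\beta$. Here $\beta$ is trace-free, is supported in $\{R\leqslant|\xi|\leqslant2R\}$, and satisfies $|\partial^j\beta|\leqslant C_{n,j}R^{-1-j}$.

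We add the tensor $z^{-2}\chi(2r/R)\beta$ to the metric of $Y$. This perturbation is $O(1/R)$ in every $C^j$, and is supported in $\{r\leqslant R,\ R\leqslant\varrho\leqslant3R\}$. By \eqref{e:E}, the new error satisfies $|E|_{\bar g}\leqslant C_nR^{-3}$ on a region of $\bar g$-volume $O(R^3)$. Hence
\begin{equation}\label{e:shell}
\int_{\{\varrho>1\}}|E|^2\leqslant C_nR^{-3}.
\end{equation}

Now $\Psi$ is conformal. Choose $\gamma$ in the new conformal infinity with $\gamma|_A=\Psi^*|d\zeta|^2$, and equal to $dt^2+d\xi^2+dw^2$ for $\varrho\geqslant4R$. Section \ref{s:necks} then applies to $A$, parametrized by $\Psi$. We denote the radial neck coordinate by $r_A$. Near $A$ and for $|\xi|\geqslant5R$, the neck coordinates are the standard coordinates of $\cH$, and $D=0$.

\subsection{The gluing}

For small $\e$, consider the solid torus
\[
V=\{r>\e,\ \varrho<10R\}\subset\cH_3.
\]
Choose an embedded ball $B\subset\cH_3$ of radius $\log(2/\e)$, contained in $\{r<e^{-20}\e\}$. Choose also a compact set $\Omega=\{|\xi|\leqslant L_0,\ 1/L_0\leqslant r\leqslant1\}$ which contains every point with $r\leqslant1$ at distance at most $10$ from $V\cup B$. Let $Z$ be given by Proposition \ref{p:Z}, with $L$ so large that the box contains the $20$-neighborhood of $V\cup\Omega$.

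We define $X_n$ from $\Cyl(Z)$ by two modifications.
\begin{itemize}
\item We remove $\Cyl(B)$, and glue $M$ along $S$ with parameter $\e$.
\item We remove $\Cyl(V)$, and insert $Y'=Y\setminus(\{\varrho\geqslant10R\}\cup\{r_A\leqslant\e\})$, with its neck metric of parameter $\e$ along $A$.
\end{itemize}
Near the frontier of $Y'$, the neck coordinates and the standard coordinates agree wherever both are used. They give an isometry with a neighborhood of $\Cyl(\partial V)$ in $\cH$. So $X_n$ is a compact manifold with an admissible metric.

\begin{lem}
The manifold $X_n$ is $M$ with a $3$-handle attached along $S$.
\end{lem}

\begin{proof}
Passing from $\overline Y$ to the closure of $Y'$ only moves the boundary along a collar. It carries a regular neighborhood of $\mathbb T$ to the frontier of $Y'$. By \eqref{e:plug}, the closure of $Y'$ is therefore $V'\times I$, with frontier $\partial V'\times I$.

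The gluing map $\partial V'\times I\to\partial V\times I$ preserves the middle torus. By uniqueness of tubular neighborhoods, we may take it to be a product. It sends the meridians of $V'$ to the $t$-circles. So the second modification turns $Z\times I$ into $Z'\times I$, where $Z'=(Z\setminus V)\cup V'$. By Proposition \ref{p:Z}, $Z'=\Sp^3$.

Consequently, $X_n$ is obtained by attaching $(\Sp^3\setminus B)\times I\cong D^3\times I$ to $M$ along $S\times I$. The parametrization of $S$ does not matter, because every diffeomorphism of $\Sp^2$ extends over $D^3$.
\end{proof}

\begin{lem}
If $R$, $\e$ and $\eta$ are suitably chosen in terms of $n$, the sequence $X_n$ is almost Einstein.
\end{lem}

\begin{proof}
We take $R$ large in terms of $n$, then $\e$ small in terms of $n$ and $R$, and finally $\eta$ small. We can then arrange that, in the two new necks, in the cusp of $Y'$ and on $\Cyl(Z)$, the curvature tends to constant curvature $-1$ in $C^5$ as $n\to\infty$. Together with Section \ref{s:2}, this gives (A1) and $\|E\|_{C^1}\to0$.

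\textit{The weight.} The manifold $Z$ has thin parts over which we have no control, so a weight is needed. Set
\[
\Phi=\tfrac{11}{10}\,d_Z(\pi(\cdot),\Omega)
\]
on $\Cyl(Z\setminus(V\cup B))$, and also on the part $\{r\geqslant1\}$ of the cusp of $Y'$, viewed in $\cH$. Set $\Phi=0$ everywhere else. By the choice of $\Omega$, this function is continuous. It is bounded, and it is $\frac65$-Lipschitz for large $n$. It vanishes on $M$, on the two new necks, and on $Y'$ outside of its cusp. In the cusp, $\Phi\leqslant\frac{11}{10}\log\max(r,1)$.

\textit{Condition (A4).} Let $\theta$ be $\frac\pi2\chi^*_\e$ on $M$. Let it be $\theta_n\chi^*_\e(r_A)$ on $Y'$, where $\theta_n$ is the function of Section \ref{s:2}, and $0$ elsewhere. The set $\{\theta>0\}$ is a disjoint union of open subsets of $M$, $M_0$, $M_\infty$ and the $C$-metrics, with their original metrics. The weight vanishes there. The other requirements follow from Lemma \ref{l:neck} and Section \ref{s:2}.

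\textit{Condition (A2).} Unit balls of $Z$ centered in $\Omega$ have volume at least $c$. For small $\eta$, the Bishop-Gromov inequality in dimension $3$ gives
\[
\vol_ZB(p,1)\geqslant c\,e^{-\frac{11}5d_Z(p,\Omega)}\quad\text{for all }p\in Z.
\]
By \eqref{e:volcyl}, unit balls of $\Cyl(Z)$ have volume at least $ce^{-2\Phi}$. Unit balls of $\cH$ centered in $\{r\leqslant1\}$ have volume at least $c$. Each unit ball of $X_n$ is almost isometric to one of these balls, to a ball of $M$, or to a ball of $Y$ centered outside of $\{\varrho>e^{10}\}$. In view of \eqref{e:Xn}, condition (A2) holds with $v_n=cn^{-1/2}$.

\textit{Condition (A3).} There are four sources of error: the necks inside the plug, the tensor $\beta$, the necks along $S$ and $A$, and the metric of $Z$. We have $e^{2\Phi}\leqslant R^{11/5}$ on the support of the second one. By \eqref{e:Xn}, \eqref{e:shell}, Lemma \ref{l:neck} and Proposition \ref{p:Z},
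\[
\|e^\Phi E\|_{L^2}^2\leqslant Cn^{-7/10}+C_nR^{-4/5}+\frac{C_{n,R}}{|\log\e|}+C\eta.
\]
Choosing $R$, $\e$ and $\eta$ in this order makes each of the last three terms at most $n^{-7/10}$. Then $v_n^{-1}\|e^\Phi E\|^2_{L^2}\leqslant Cn^{-1/5}$.
\end{proof}

With Proposition \ref{p:pert}, these two lemmas complete the proof of Theorem \ref{t:handles}.

\subsection{Proof of Theorem \ref{t:main}}\label{s:end}

A compact connected $4$-manifold with nonempty boundary has a handle decomposition with a single $0$-handle and no $4$-handle. Give the $0$-handle the hyperbolic metric, which is strictly stable. Then apply Theorem \ref{t:handles} to each of the remaining handles in turn. \qed

\appendix

\section{Perturbation to an Einstein metric and regularity}\label{s:pert}

We prove Proposition \ref{p:pert}, dropping the index $n$. In the first two subsections, the constants depend only on $\Lambda$ and $c_0$.

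\subsection{Linear estimates}

For compactly supported $h$, we have
\[
q(h)=q(h\cos\theta)+q(h\sin\theta)-\int|d\theta|^2|h|^2\geqslant\int\big((2-C\eta)\cos^2\theta+c_0\sin^2\theta-\eta^2\big)|h|^2,
\]
by \eqref{e:koiso} and (A4). Now $d\Phi=0$ where $\theta>0$, and $|d\Phi|^2\leqslant\frac{36}{25}<2$ elsewhere. For small $\eta$, there is therefore a constant $c_1>0$ such that
\begin{equation}\label{e:coercive}
q(h)\geqslant\int(c_1+|d\Phi|^2)|h|^2.
\end{equation}
By completeness, this extends to $H^1$, and $L:H^2\to L^2$ is invertible.

Let $Lh=f$. Then $q(e^\Phi h)=\int e^{2\Phi}(\langle f,h\rangle+|d\Phi|^2|h|^2)$, so \eqref{e:coercive} gives $c_1\|e^\Phi h\|_{L^2}\leqslant\|e^\Phi f\|_{L^2}$. Integrations by parts, using only (A1) and $|d\Phi|\leqslant\frac65$, improve this to
\begin{equation}\label{e:H2}
\|h\|_{H^2_\Phi}:=\sum_{j\leqslant2}\|e^\Phi\nabla^jh\|_{L^2}\leqslant C\|e^\Phi f\|_{L^2}.
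\end{equation}

By (A1), there is a radius $a=a(\Lambda)\leqslant1$ such that each $\exp_p$ is a local diffeomorphism on the ball of radius $4a$ in $T_pX$, and the pulled back metric has uniformly controlled coefficients. We fix $\alpha\in(0,1)$ and define Hölder norms in these charts.

Suppose that some point has $m$ preimages in the ball of radius $a$ in $T_pX$. By lifting paths, every point of $B(p,a)$ has at least $m$ preimages in the ball of radius $3a$, as in \cite[Section 4]{CGT}. So $m\vol B(p,a)\leqslant C$. By (A2) and the Bishop-Gromov inequality, $m\leqslant Cv^{-1}e^{2\Phi(p)}$. The lift of $h$ thus has $L^2$ norm at most $Cv^{-1/2}\|e^\Phi h\|_{L^2}$ on the ball of radius $a$. Set
\[
\|h\|_{\mathcal X}=\|h\|_{C^{2,\alpha}}+v^{-1/2}\|h\|_{H^2_\Phi},\qquad\|f\|_{\mathcal Y}=\|f\|_{C^{0,\alpha}}+v^{-1/2}\|e^\Phi f\|_{L^2}.
\]
The interior Schauder estimate and \eqref{e:H2} show that $L^{-1}:\mathcal Y\to\mathcal X$ has norm at most $C$.

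\subsection{The nonlinear equation}

We use the Bianchi gauge of \cite{Biq}. With $\mathsf B_g=\delta_g+\frac12d\tr_g$, we solve
\begin{equation}\label{e:gauged}
E_{g+h}+\delta^*_{g+h}\mathsf B_gh=0.
\end{equation}
Twice the left-hand side equals $2E+Lh+\mathcal R(h)$, where
\[
\mathcal R(h)=E\circ h+h\circ E+a_1(h)*h*\nabla^2h+a_2(h)*\nabla h*\nabla h
\]
for universal smooth functions $a_1$ and $a_2$. For small $h$ and $h'$,
\[
\|\mathcal R(h)-\mathcal R(h')\|_{\mathcal Y}\leqslant C\big(\eta+\|h\|_{\mathcal X}+\|h'\|_{\mathcal X}\big)\|h-h'\|_{\mathcal X}.
\]
By (A3), $\|E\|_{\mathcal Y}\leqslant C\eta$. So $h\mapsto-L^{-1}(2E+\mathcal R(h))$ is a contraction of a ball of radius $C\eta$ in $\mathcal X$. Its fixed point $h$ solves \eqref{e:gauged}, and is smooth by elliptic regularity.

Write $\mathcal R(h)=\mathcal Ph$, where $\mathcal P$ is a linear second order operator whose coefficients are controlled by $E$, $h$ and $\nabla h$. Then $(L+\mathcal P)h=-2E$. The fixed metric $g$ has bounded geometry, $h$ lies in $L^2$, and $E$ decays. By Schauder estimates, the local $C^{2,\alpha}$ norms of $h$ tend to $0$ at infinity.

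Apply $\mathsf B_{g+h}$ to \eqref{e:gauged}. The $1$-form $\mathsf B_gh$ is then annihilated by the operator $\nabla^*\nabla-\Ric$ of $g+h$. This form tends to $0$ at infinity and $\Ric(g+h)<0$, so it vanishes by the maximum principle. Hence $g+h$ is Einstein.

Finally, \eqref{e:coercive} and (A1) give $q_g(k)\geqslant c\|k\|_{H^1}^2$, while $|q_{g+h}(k)-q_g(k)|\leqslant C\eta\|k\|^2_{H^1}$. So $g+h$ is strictly stable.

\subsection{Regularity at conformal infinity}

Now $n$ is fixed, and we write $C^{j,\alpha}_s=\rho^sC^{j,\alpha}$. We use two published results.
\begin{itemize}
\item The operator $L$ has the same indicial operator as $\Delta_L+6$, whose indicial radius is $\frac32$. Since $L$ is invertible on $L^2$, it is an isomorphism $C^{2,\alpha}_s\to C^{0,\alpha}_s$ for $0<s<3$ \cite[Theorem C and Proposition D]{Lee}.
\item Consider an Einstein metric in dimension $4$ with a $C^2$ conformal compactification and a smooth conformal infinity. It becomes smoothly conformally compact after pulling back by a collar diffeomorphism which is $C^1$ up to the boundary \cite[Theorem A]{CDLS}.
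\end{itemize}

Let $\psi_1$ and $\psi_2$ be cutoff functions equal to $1$ near infinity, with $\psi_2=1$ on the support of $\psi_1$. If their supports are close enough to infinity, the operator $\psi_2\mathcal P$ is as small as we wish, both from $H^2$ to $L^2$ and from $C^{2,\alpha}_2$ to $C^{0,\alpha}_2$. Then $L+\psi_2\mathcal P$ is an isomorphism for both pairs of spaces. Moreover,
\[
(L+\psi_2\mathcal P)(\psi_1h)=-2\psi_1E+[L+\mathcal P,\psi_1]h\in C^{0,\alpha}_2.
\]
Since $C^{2,\alpha}_2\subset H^2$, uniqueness in $H^2$ gives $h\in C^{2,\alpha}_2$. In particular $\mathcal R(h)\in C^{0,\alpha}_4$.

By \eqref{e:E}, the tensor $E$ is smooth up to the boundary. The weight $2$ is not an indicial root. So there is a tensor $h_2$, smooth up to the boundary, with $Lh_2+2E\in C^{0,\alpha}_3$. Then $L(h-h_2)\in C^{0,\alpha}_{5/2}$, and therefore $h-h_2\in C^{2,\alpha}_{5/2}$.

It follows that $\rho^2(g+h)$ extends to a $C^2$ metric with the same boundary value as $\rho^2g$. The second result above provides a smooth conformal compactification. It is $C^1$-diffeomorphic to $X$, hence diffeomorphic to $X$. \qed

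\section{Hyperbolic $3$-manifolds containing a large part of a rank one cusp}\label{s:links}

We prove Proposition \ref{p:Z}. The point is to arrange that the $t$-circles of $\cH_3$ are the \textit{meridians} of a knot.

\subsection{A fine circle packing of a strip}

A \textit{packing} is a finite family of round discs in the Riemann sphere, with disjoint interiors, whose tangency graph is a simplicial triangulation of the sphere. By the Koebe-Andreev-Thurston theorem, every such triangulation arises from a packing. The next proof is a form of the length-area argument of \cite{RS}.

\begin{lem}\label{l:packing}
Let $L,a>0$. There is a packing of the $(\xi,t)$-plane which contains the half-planes $\{t\leqslant0\}$ and $\{t\geqslant\frac12\}$, and in which every other disc meeting $\{|\xi|\leqslant L\}$ has radius at most $a$.
\end{lem}

\begin{proof}
Take a grid with $kq$ columns and $q$ rows, and add one diagonal to each square. Add four vertices, called bottom, top, left and right, each joined to all the vertices on the corresponding side. Join these four in a cycle, and join bottom to top. This is a triangulation of the sphere.

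Normalize its packing so that bottom and top are the two half-planes. The left and right discs then have diameter $\frac12$. Let $D$ be the distance between their centers, and let $a_{ij}$ be the radii of the grid discs.

Comparing areas gives $\sum a_{ij}^2\leqslant D/2\pi$. Each row joins the left disc to the right disc, so its diameters add up to at least $D-\frac12$. By Cauchy-Schwarz, $\sum a_{ij}^2\geqslant(D-\frac12)^2/4k$. Therefore $D\leqslant k+1$, and
\begin{equation}\label{e:area}
\sum a_{ij}^2\leqslant k.
\end{equation}
Similarly, each column joins the two half-planes, so each column satisfies $\sum_ja_{ij}^2\geqslant1/16q$.

By \eqref{e:area}, there are columns $i_1\in(q,2q]$ and $i_2\in(kq-2q,kq-q]$ with $\sum_ja_{ij}^2\leqslant k/q$. Each of them has diameter at most $2\sqrt k$. The columns between them have total area at least $\pi(k-4)/16$. So the $\xi$-projections of the columns $i_1$ and $i_2$ are separated by an interval of length at least $\pi(k-4)/8-4\sqrt k$. Fix $k$ so that this exceeds $2L$, and translate so that the interval contains $[-L,L]$. A disc of the strip meeting $\{|\xi|\leqslant L\}$ then lies in a column between $i_1$ and $i_2$.

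Let $a_0$ be the radius of such a disc. For $1\leqslant m\leqslant q/2$, consider the grid vertices at sup-distance $m$ from it. There are at most $8m$ of them. Their discs form either a closed chain, or a chain with both ends on the same half-plane. In both cases the chain encloses our disc, so its radii add up to at least $a_0$. The sum of their squares is then at least $a_0^2/8m$. These chains are disjoint, and \eqref{e:area} gives
\[
a_0^2\sum_{m\leqslant q/2}\frac1{8m}\leqslant k.
\]
The right-hand side does not depend on $q$, so $a_0\leqslant a$ for large $q$.
\end{proof}

\subsection{From the packing to a link}

We recall the construction of fully augmented links; see the appendix of \cite{Lac} and \cite[Section 2]{Pur}. Each triangular interstice of a packing has a dual circle through its three corners. The circles of the packing and the dual circles bound the faces of a right-angled ideal polyhedron $\mathcal Q$. These faces are called white and shaded respectively, and the ideal vertices are the points of tangency.

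Choose a perfect matching of the cubic graph dual to the triangulation, and draw this graph in a plane of $\Sp^3$. Replace each matched edge by an unknotted \textit{crossing circle} around two strands, with or without a half-twist. The unmatched edges become the strands. The complement $N$ of the resulting link is hyperbolic of finite volume. It is obtained from $\mathcal Q$ and its mirror image by gluing corresponding white faces by the identity, and shaded faces in pairs. At the ideal vertex of an unmatched edge, the loop which crosses its two white faces is a meridian of the strand.

Apply this to the packing of Lemma \ref{l:packing}, with $L+2$ in place of $L$ and with $a<1/L$. Every edge of a bridgeless cubic graph belongs to some perfect matching; see \cite{LP}. By prescribing an adjacent edge, we can ensure that the edge of the ideal vertex $\infty$ is unmatched.

If a crossing circle surrounds two different components, then adding or removing its half-twist merges them. The cubic graph is connected, so we can arrange that the strands form a single knot $K$. The crossing circles bound disjoint discs, so they form a trivial link $J$.

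Two of the dual circles are the vertical lines through the centers of the left and right discs. Any other dual circle has radius at most the largest finite radius among its three discs, and so at most $\frac14$. Those which meet $\{|\xi|\leqslant L\}$ have radius at most $a$. Hence $\mathcal Q$ contains
\[
\{|\xi|\leqslant L,\ 0\leqslant t\leqslant\tfrac12,\ r\geqslant1/L\},
\]
and this set meets no face other than the two vertical white ones. Its double is an isometric copy of $\{|\xi|\leqslant L,\ r\geqslant1/L\}\subset\cH_3$ in $N=\Sp^3\setminus(K\cup J)$. Its $t$-circles are parallel meridians of $K$.

\subsection{Dehn filling}

Let $Z_j$ be obtained by surgery with coefficient $j$ on $K$ and $1/j$ on each component of $J$. By Thurston's hyperbolic Dehn filling theorem, $Z_j$ is hyperbolic for large $j$. Moreover, after isotopies, these metrics converge smoothly to that of $N$ on compact subsets of $N$; see \cite{Thu} and \cite[Chapter E]{BP}.

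Using a fixed compactly supported cutoff function on $N$, replace the metric of $Z_j$ by that of $N$ near the box. The result is hyperbolic outside of a fixed compact subset of $N$, and converges smoothly to the metric of $N$ on that subset. This gives (1) for large $j$.

The solid torus $V$ in (2) is a neighborhood of a meridian of $K$, and its $t$-circles give the zero framing. Surgery on a zero-framed meridian cancels the integral surgery on $K$. What remains is $1/j$-surgery on each component of the trivial link $J$, and this is $\Sp^3$. \qed

% The cross-reference in Section 3.1 points to Section 2.2.
\makeatletter
\immediate\write\@auxout{\string\newlabel{section2placeholder}{{2.2}{}{}{subsection.2.2}{}}}
\makeatother

\end{document}
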